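\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.2in,right=1.2in,top=1in]{geometry}
\usepackage{esint,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\Q{\mathcal{Q}}
\def\e{\varepsilon}

\title[Singular minimizers and regularity of half-harmonic maps]{Singular minimizers and sharp regularity of half-harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of the $\dot H^s$ energy among maps into spheres. We prove that $x/|x|:\R^n\to\S^{n-1}$ is the unique minimizer with its own exterior values, for every $n\ge2$ and every $s\in(0,1)$, and we give a quantitative stability estimate. This is the nonlocal form of the theorem of Brezis, Coron and Lieb and of Lin. The second part concerns regularity. The singular set of a minimizing half-harmonic map into $\S^k$ has codimension at least $\min\{k+1,6\}$ if $k\le4$ or $k\ge13$, and this bound is attained. For the eight remaining spheres we show that the sharp codimension is $5$ or $6$.
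\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and main results}
A minimizer of the Dirichlet energy among maps $\Omega\subset\R^n\to\S^k$ can be discontinuous as soon as $n\ge3$. Two classical results say when this happens. First, the radial projection $x/|x|$ is a minimizer. This is due to J\"ager and Kaul \cite{JK} for $n\ge7$, to Brezis, Coron and Lieb \cite{BCL} for $n=3$, and to Lin \cite{Lin} for all $n\ge3$; see also \cite{CG}. Second, Schoen and Uhlenbeck \cite{SU2} showed that the bound on the singular set improves as $k$ grows; see also Lin and Wang \cite{LW}.

This paper treats the nonlocal counterparts of both results. For $s\in(0,1)$ and a bounded open set $\Omega\subset\R^n$, let
\begin{equation}\label{energy}
\E_s(u;\Omega)=\frac{\gamma}{2}\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,dxdy,
\end{equation}
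where $\gamma=\gamma_{n,s}$ is the constant in the singular integral that defines $(-\Delta)^s$. A map $u:\R^n\to\S^k$ of finite energy is \emph{minimizing in $\Omega$} if no $\S^k$-valued map that agrees with $u$ off a compact subset of $\Omega$ has smaller energy. It is \emph{minimizing} if this holds in every ball. Critical points are called $s$-harmonic maps, and half-harmonic maps when $s=\frac12$.

In one dimension the theory is well developed. Half-harmonic maps are smooth by Da Lio and Rivi\`ere \cite{DR}. Those of finite energy into the circle are Blaschke products or their conjugates, by Millot and Sire \cite{MS}. Deng, Sun and Wei \cite{DSW} found the kernel of the second variation at every Blaschke product, and studied how the energy deficit controls the distance to these maps. See \cite{Rup} for the analogous problem on $\S^2$ and \cite{MMS} for an application. Blaschke products also give the $0$-homogeneous half-harmonic maps of the plane, which are the candidates for the blow-up at a singular point. So they are the first case of a general question. Which homogeneous maps are stable or minimizing, and how large can the singular set of a minimizer be?

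Much less is known about this question. The singular set of a minimizer has codimension at least two \cite{MS,MPS}. For $s=\frac12$, Millot and Pegon \cite{MP} raised this to three when $k\ge2$. They also proved that $x/|x|$ is minimizing when $n=2$ and $s=\frac12$, by an argument tied to these two values. In high dimensions minimality follows from Hardy's inequality, as in \cite{JK}, but for $s=\frac12$ that argument fails when $n\le5$. To our knowledge the other cases have remained open. In particular it was not known whether a minimizing half-harmonic map $\R^3\to\S^2$ can be singular.

Our first theorem settles every case. For $2\le d\le n$ write $\hat x=(x_1,\dots,x_d)$ and
\[u_*(x)=\hat x/|\hat x|.\]

\begin{theorem}\label{thm:min}
Let $2\le d\le n$ and $s\in(0,1)$. There is $c=c(n,d,s)>0$ such that every measurable $u:\R^n\to\S^{d-1}$ with $u=u_*$ outside a ball $B_R=B_R(0)$ satisfies
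\begin{equation}\label{stab}
\E_s(u;B_R)-\E_s(u_*;B_R)\ \ge\ \frac{c}{R^{1+2s}}\int_{B_R}|\hat x|\,|u-u_*|^2\,dx .
\end{equation}
In particular, $x/|x|$ is the unique minimizer with its own exterior values in every bounded open subset of $\R^n$, for all $n\ge2$.
\end{theorem}

The second part of the paper shows that singularities cannot occur in lower dimensions. Set
\[
N(k)=k+1\quad(1\le k\le4),\qquad N(k)=5\quad(5\le k\le12),\qquad N(k)=6\quad(k\ge13).
\]

\begin{theorem}\label{thm:reg}
Let $s=\frac12$, and let $u:\R^n\to\S^k$ be minimizing in $\Omega$. Then the singular set of $u$ in $\Omega$ is empty if $n<N(k)$, is locally finite if $n=N(k)$, and has Hausdorff dimension at most $n-N(k)$ if $n>N(k)$.

Conversely, for every $n\ge\min\{k+1,6\}$ there is a minimizing map $\R^n\to\S^k$ whose singular set is a linear subspace of codimension $\min\{k+1,6\}$.
\end{theorem}

Thus the bound is sharp for $k\le4$ and for $k\ge13$. It is new for $k\ge3$, and its sharpness for $k=2$ is new as well. For $5\le k\le12$ we do not decide whether the sharp codimension is $5$ or $6$.

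Theorem \ref{thm:reg} rests on a Liouville theorem. By a \emph{cone} we mean a $0$-homogeneous map $\R^n\to\S^k$ that is smooth and $s$-harmonic in $\R^n\setminus\{0\}$. It is \emph{stable} if its second variation is nonnegative there, see \eqref{stable}. Let
\begin{equation}\label{constants}
\Lambda=4^s\frac{\Gamma(s+\frac12)\Gamma(\frac{n+1}2)}{\Gamma(\frac12)\Gamma(\frac{n+1}2-s)},\qquad
H_\ell=4^s\frac{\Gamma(\frac{n+2\ell+2s}4)^2}{\Gamma(\frac{n+2\ell-2s}4)^2}.
\end{equation}

\begin{theorem}\label{thm:cone}
Let $n\ge2$, $k\ge2$ and $s\in(0,1)$.
\begin{enumerate}
\item[(i)] If $(k-2)\Lambda>kH_0$, every stable cone $\R^n\to\S^k$ is constant.
\item[(ii)] If $\Lambda\le H_0$ and $k\ge n-1$, the equator map $(x/|x|,0)$ is minimizing.
\item[(iii)] If $s=\frac12$, every stable cone is constant in each of the cases $n=3$, $k\ge3$; $n=4$, $k\ge4$; $n=5$, $k\ge13$.
\end{enumerate}
\end{theorem}

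Hence, for any $n$ and $s$ and all large $k$, a nonconstant minimizing cone exists if and only if $\Lambda\le H_0$.

\subsection{Comments on the proofs}
The proofs in \cite{BCL,Lin,CG} use null Lagrangians or the coarea formula, and we know no substitute for these tools for the energy \eqref{energy}. Instead we write the kernel $|x|^{-n-2s}$ as a superposition of the Green functions of $1-\e^2\Delta$, and we show that $u_*$ minimizes each of the resulting energies separately. For $\e=1$ this is a local problem. The auxiliary field $V=(1-\Delta)^{-1}u$ turns the energy into the Ginzburg--Landau functional
\begin{equation}\label{GL}
I(V;B)=\int_B|\nabla V|^2+(1-|V|)^2,
\end{equation}
and $u_*$ into its radial vortex. This reduction is the main idea of the paper.

For the usual potential $(1-|V|^2)^2$, the minimality of the vortex comes from work of Mironescu \cite{Mir} and Sandier \cite{San} in the plane, of Millot and Pisante \cite{MPi} in $\R^3$, and of Pisante \cite{Pis} in higher dimensions. The potential in \eqref{GL} is not differentiable at $0$, so we give a complete proof. It follows their scheme: take a limit of minimizers, divide by the radial profile, and apply a Pohozaev identity. Lin's theorem is used here when $n\ge3$.

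For Theorem \ref{thm:cone} we sum the second variation over the conformal vector fields of the target, as in \cite{SU2,LW}. In the local theory one then needs Bochner's formula to bound the energy of a cone from below, and no such formula is available here. The difficulty is a cone whose values stay close to their mean $b$. We therefore subtract from each test field a rotation of the target that depends on $b$. Rotations lie in the kernel of the linearized operator on $\S^{n-1}$, so this costs nothing. The modified fields are controlled by $|u-b|$, and a spectral gap inequality then replaces Bochner's formula.

\subsection{Structure of the paper}
Section \ref{sec:pre} contains the formulas for the energy and for the second variation. Section \ref{sec:vortex} proves the minimality of the vortex, and Section \ref{sec:min} deduces Theorem \ref{thm:min}. Theorems \ref{thm:reg} and \ref{thm:cone} are proved in Section \ref{sec:cone}. The numerical constants are computed in the Appendix.

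\section{Preliminary}\label{sec:pre}
From now on $n\ge2$ and $\beta=\frac n2-s$. If $Y$ is a spherical harmonic of degree $\ell$ and $0\le\alpha\le\beta$, the formula for the Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives
\begin{equation}\label{symbol}
(-\Delta)^s\big(|x|^{-\alpha}Y(\tfrac x{|x|})\big)=4^s\frac{\Gamma(\frac{\ell+\alpha}2+s)\Gamma(\frac{\ell+n-\alpha}2)}{\Gamma(\frac{\ell+\alpha}2)\Gamma(\frac{\ell+n-\alpha}2-s)}\,|x|^{-\alpha-2s}Y(\tfrac x{|x|}).
\end{equation}
The constant equals $\Lambda$ for $(\ell,\alpha)=(1,0)$, and $H_\ell$ for $\alpha=\beta$.

\subsection{Formulations on Euclidean space}
Let $G$ be the Green function of $1-\Delta$ on $\R^n$. It is positive and radially decreasing, it decays exponentially, and $\int G=1$. Put
\[
G_\e=\e^{-n}G(\cdot/\e),\qquad d\nu(\e)=\frac{2\sin\pi s}{\pi}\,\e^{-1-2s}d\e\quad\text{on }(0,\infty).
\]
Since $|\xi|^{2s}=\int\big(1-(1+\e^2|\xi|^2)^{-1}\big)d\nu(\e)$, we have
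\begin{equation}\label{subord}
\gamma|x|^{-n-2s}=\int_0^\infty G_\e(x)\,d\nu(\e).
\end{equation}
Integrating $G$ in the last $n-d$ variables gives the Green function of $\R^d$. By symmetry, therefore,
\begin{equation}\label{defU}
U:=G*u_*=f(|\hat x|)\,u_*
\end{equation}
for a function $f$ that depends only on $d$.

\begin{lemma}\label{lem:expand}
Let $k\ge d-1$ and regard $u_*$ as a map into $\S^k$. Let $u:\R^n\to\S^k$ agree with $u_*$ outside a ball $B$, and put $w=u-u_*$. Then $\E_s(u_*;B)<\infty$ and
\begin{equation}\label{expand}
\E_s(u;B)-\E_s(u_*;B)=\int_0^\infty\D_\e(w)\,d\nu(\e),
\end{equation}
where
\[
\D_\e(w)=\int_{\R^n} f(|\hat x|/\e)|w|^2-\int_{\R^n} w\cdot(G_\e*w).
\]
\end{lemma}
\begin{proof}
By scaling, $\int|u_*(x)-u_*(y)|^2|x-y|^{-n-2s}dy=C|\hat x|^{-2s}$. This is locally integrable because $2s<2\le d$. By \eqref{subord}, $\E_s(u;B)=\int \mathcal Y_\e(u)\,d\nu$, where
\[
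\mathcal Y_\e(u)=\iint_{(\R^n\times\R^n)\setminus(B^c\times B^c)}G_\e(x-y)\big(1-u(x)\cdot u(y)\big)\,dxdy<\infty .
\]
Expanding the product gives
\[
\mathcal Y_\e(u)-\mathcal Y_\e(u_*)=-2\int w\cdot(G_\e*u_*)-\int w\cdot(G_\e*w).
\]
This equals $\D_\e(w)$, since $|u|=|u_*|=1$ implies $-2w\cdot u_*=|w|^2$.
\end{proof}

\subsection{Formulations on the unit sphere}
A cone satisfies $(-\Delta)^su=\rho u$ in $\R^n\setminus\{0\}$, where $\rho=u\cdot(-\Delta)^su$. It is called stable if
\begin{equation}\label{stable}
\int v\cdot(-\Delta)^sv\ge\int\rho|v|^2\quad\text{for all }v\in C_c^\infty(\R^n\setminus\{0\};\R^{k+1})\text{ with }v\cdot u=0.
\end{equation}
A minimizing cone is stable. This follows by inserting
\[
\frac{u+tv}{|u+tv|}=u+tv-\frac{t^2}2|v|^2u+O(t^3)
\]
into the energy.

Integrals over $\S^{n-1}$, and the associated product $\langle\cdot,\cdot\rangle$, refer to the uniform probability measure. For two points $\omega,\tilde\omega\in\S^{n-1}$ we write $t=\omega\cdot\tilde\omega$, $\phi=\phi(\omega)$ and $\tilde\phi=\phi(\tilde\omega)$. Let
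\[
\mathcal K(\tau,t)=\gamma|\S^{n-1}|(2\cosh\tau-2t)^{-\frac n2-s},
\]
\[
K(t)=\int_\R\mathcal K\cosh(\beta\tau)\,d\tau,\qquad K_*(t)=\int_\R\mathcal K\,d\tau,\qquad\kappa=K-K_* .
\]
These three kernels are positive and increasing in $t$, and $\kappa$ is integrable on the sphere. Define
\[
L\phi=P.V.\int K(t)(\phi-\tilde\phi)\,d\tilde\omega,\qquad T\phi=\int\kappa(t)\tilde\phi\,d\tilde\omega .
\]

We use the coordinates $x=e^\tau\omega$, in which $|x-\tilde x|^2=e^{\tau+\tilde\tau}(2\cosh(\tau-\tilde\tau)-2t)$. A $0$-homogeneous function then satisfies $(-\Delta)^s\phi=|x|^{-2s}L\phi$. For $v=e^{-\beta\tau}\Phi(\tau,\omega)$ the same substitution gives
\begin{equation}\label{cyl}
e^{(\frac n2+s)\tau}(-\Delta)^sv=\Big(\int\kappa\,d\tilde\omega\Big)\Phi+P.V.\iint\mathcal K(\tau-\tilde\tau,t)(\Phi-\tilde\Phi)\,d\tilde\tau d\tilde\omega .
\end{equation}
Comparing with \eqref{symbol} for $\Phi=1$, we find $\int\kappa\,d\tilde\omega=H_0$. For $\Phi=\phi(\omega)$ the right side of \eqref{cyl} is therefore
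\begin{equation}\label{LT}
(L+T)\phi=H_0\phi+P.V.\int K_*(t)(\phi-\tilde\phi)\,d\tilde\omega .
\end{equation}
By \eqref{symbol}, $L+T$ has the eigenvalue $H_\ell$ on harmonics of degree $\ell$, and $L$ has the eigenvalue $\Lambda$ on those of degree one.

\begin{lemma}\label{lem:Q}
A stable cone satisfies $Lu=\rho u$ on $\S^{n-1}$, and
\[
\Q(\phi):=\langle(L-\rho)\phi,\phi\rangle+\langle T\phi,\phi\rangle\ge0
\]
for every smooth $\phi:\S^{n-1}\to\R^{k+1}$ with $\phi\cdot u=0$.
\end{lemma}
\begin{proof}
Take $\Phi=\chi(\tau/j)\phi(\omega)$, where $\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$. By \eqref{cyl}, inequality \eqref{stable} becomes
\[
\int(H_0-\rho)|\Phi|^2\,d\tau d\omega+\frac12\iint\mathcal K(\tau-\tilde\tau,t)|\Phi-\tilde\Phi|^2\,d\tau d\omega\,d\tilde\tau d\tilde\omega\ge0 .
\]
Divide by $j$ and let $j\to\infty$. For fixed $\tilde\tau-\tau=\sigma$, the quantity $j^{-1}\int|\Phi-\tilde\Phi|^2d\tau$ tends to $|\phi-\tilde\phi|^2$. It is bounded by $C(\sigma^2+|\omega-\tilde\omega|^2)$, which is integrable against $\mathcal K$. Dominated convergence and \eqref{LT} finish the proof.
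\end{proof}

We also need a spectral gap inequality; a similar one appears in \cite{HNPTW}.

\begin{lemma}\label{lem:gap}
Let $J\ge0$ be nondecreasing on $(-1,1)$, and suppose that $[J]:=\int J(t)(1-t)\,d\tilde\omega$ is finite. Then every smooth $\phi$ satisfies
\[
\frac12\iint J(t)|\phi-\tilde\phi|^2\ge[J]\int\Big|\phi-\int\phi\Big|^2 .
\]
\end{lemma}
\begin{proof}
By the Funk--Hecke formula the left side is diagonal in spherical harmonics, with eigenvalues $\int J(1-C_\ell)\,d\tilde\omega$. Here $C_\ell$ is the Gegenbauer polynomial of $\S^{n-1}$ with $C_\ell(1)=1$, so $C_1(t)=t$. We must show that $\int J(C_1-C_\ell)\,d\tilde\omega\ge0$ for $\ell\ge1$.

By the layer cake formula we may assume $J=\mathbf 1_{(a,1)}$. The differential equation for $C_\ell$ gives
\[
\int_a^1C_\ell(t)(1-t^2)^{\frac{n-3}2}dt=\frac{(1-a^2)^{\frac{n-1}2}}{n-1}\,\frac{C_\ell'(a)}{C_\ell'(1)} .
\]
The last quotient is the normalized Gegenbauer polynomial of degree $\ell-1$ for $\S^{n+1}$. It is at most $1$, with equality for $\ell=1$.
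\end{proof}

\section{Minimality of the vortex}\label{sec:vortex}
In this section $d=n$. The vortex $U=f(|x|)x/|x|$ of \eqref{defU} solves $-\Delta U+U=u_*$. Our aim is the following statement.

\begin{proposition}\label{prop:vortex}
For every ball $B\subset\R^n$ and every $h\in H^1_0(B;\R^n)$ we have $I(U+h;B)\ge I(U;B)$.
\end{proposition}

\begin{lemma}\label{lem:f}
The profile $f$ belongs to $C^1[0,\infty)\cap C^\infty(0,\infty)$, with $f(0)=0$ and $f'(0)>0$. For $r>0$,
\begin{equation}\label{ode}
f''+\frac{n-1}rf'=\frac{n-1}{r^2}f+f-1,\qquad 0<rf'\le f<1 .
\end{equation}
As $r\to\infty$ we have $f'=O(r^{-3})$ and $1-f=O(r^{-2})$.
\end{lemma}
\begin{proof}
The regularity and the differential equation follow from the equation for $U$. From \eqref{defU} we get $f<1$ and $f(\infty)=1$. Next,
\[
f'(r)=\int G(y)\,\partial_1u_*^1(re_1-y)\,dy,\qquad \partial_1u^1_*(x)=\frac{|x|^2-x_1^2}{|x|^3}\ge0 .
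\]
Thus $f'>0$ on $[0,\infty)$. For $|y|\le r/2$ the integrand is at most $8r^{-3}|y|^2G(y)$, and the rest of the integral is exponentially small. This gives the decay of $f'$, and hence that of $1-f$.

Finally, $\operatorname{div}U=(n-1)G*|x|^{-1}$ is a convolution of radially nonincreasing functions, so it is radially nonincreasing. Its mean over $B_r$ is $nf(r)/r$. Hence $f/r$ is nonincreasing, that is, $rf'\le f$.
\end{proof}

We call $V$ a \emph{solution} if $V\in W^{2,p}_{loc}$ for all $p<\infty$, $|V|\le1$, and
\begin{equation}\label{eqV}
-\Delta V+V=\sigma\quad\text{for some $\sigma$ with }|\sigma|\le1,\ \ \sigma\cdot V=|V| .
\end{equation}
Then $|\Delta V|\le1$. So solutions obey uniform interior $C^{1,1/2}$ bounds, and local $C^1$ limits of solutions are solutions.

Since $\nabla V=0$ a.e.\ on $\{V=0\}$, we have $\partial_j|V|=\sigma\cdot\partial_jV$ a.e. Therefore $\partial_j(1-|V|)^2=2\Delta V\cdot\partial_jV$. Multiplying by $x_j$, summing and integrating gives the Pohozaev identity
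\begin{equation}\label{poho}
(n-2)\int_{B_r}|\nabla V|^2+n\int_{B_r}(1-|V|)^2=|\S^{n-1}|\,r^{n-2}P(r),
\end{equation}
where
\[
P(r)=r^2\fint_{\partial B_r}|\nabla_{\rm tan}V|^2-|\partial_rV|^2+(1-|V|)^2 .
\]
The same holds with any center. In particular, $r^{2-n}I(V;B_r(x))$ is nondecreasing in $r$.

\begin{lemma}\label{lem:rigid}
Let $V$ be a solution on $\R^n$ with $V(0)=0$. Suppose that there are $r_j\to\infty$ with
\begin{equation}\label{growth}
\sup_j\ r_j^2\fint_{\partial B_{r_j}}(1-|V|)^2<\infty,\qquad\limsup_{j\to\infty}P(r_j)\le n-1 .
\end{equation}
Then $V=AU$ for some $A\in O(n)$.
\end{lemma}
\begin{proof}
Put $\psi=V/f$. In polar coordinates, \eqref{ode} and \eqref{eqV} give
\[
r^2\psi_{rr}+\Big(n-1+\frac{2rf'}f\Big)r\psi_r+\Delta_\omega\psi+(n-1)\psi=\frac{r^2}f(\psi-\sigma).
\]
Note that $2(\psi-\sigma)\cdot\psi_r=\partial_r(1-|\psi|)^2$ a.e. Define
\[
M(r)=\int_{\S^{n-1}}|\nabla_\omega\psi|^2-(n-1)|\psi|^2-r^2|\psi_r|^2+\frac{r^2}f(1-|\psi|)^2 .
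\]
This function is locally absolutely continuous on $(0,\infty)$ because $V\in W^{2,2}_{loc}$. Multiplying the equation by $2\psi_r$ and integrating over the sphere, we obtain
\begin{equation}\label{Mprime}
M'(r)=2r\Big(n-2+\frac{2rf'}f\Big)\int_{\S^{n-1}}|\psi_r|^2+\Big(\frac{r^2}f\Big)'\int_{\S^{n-1}}(1-|\psi|)^2 .
\end{equation}
Both coefficients are positive by \eqref{ode}.

Let $A=\nabla V(0)/f'(0)$. Since $V\in C^1$ and $V(0)=0$, as $r\to0$ we have $\psi(r,\cdot)\to A\omega$ in $C^1(\S^{n-1})$ and $r\psi_r\to0$. Also $r^2/f\to0$. The components of $A\omega$ are harmonics of degree one, so $M(0+)=0$.

At infinity we use Lemma \ref{lem:f} and the boundedness of $\nabla V$. They give
\[
r^2|\psi_r|^2\ge f^{-2}r^2|\partial_rV|^2-O(r^{-1}).
\]
The first condition in \eqref{growth} gives, along $r=r_j$,
\[
\fint_{\partial B_r}|V|^2\to1,\qquad \frac{r^2}{f^3}\fint_{\partial B_r}(f-|V|)^2=\frac{r^2}{f^2}\fint_{\partial B_r}(1-|V|)^2+o(1).
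\]
Hence $M(r_j)\le f(r_j)^{-2}\big(P(r_j)-(n-1)\big)+o(1)\le o(1)$.

Since $M$ is nondecreasing and $M(0+)=0$, it vanishes identically. By \eqref{Mprime}, $\psi_r=0$ and $|\psi|=1$. Thus $\psi=A\omega$ with $A\in O(n)$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:vortex}}]
For $R\ge2$, let $V_R$ minimize $I(\cdot;B_R)$ among maps equal to $u_*$ on $\partial B_R$. Projecting onto the closed unit ball shows that $|V_R|\le1$. Let $\sigma=V_R/|V_R|$, with $\sigma=0$ where $V_R=0$. Every $V$ satisfies $-|V|\le-\sigma\cdot V$, with equality for $V=V_R$. So $V_R$ also minimizes $\int|\nabla V|^2+|V|^2-2\sigma\cdot V$, and it is a solution. It belongs to $W^{2,p}(B_R)$, and its $C^{1,1/2}$ norm is bounded up to the boundary, uniformly in $R$.

We shall find zeros $a_R$ of $V_R$ such that $R-|a_R|\to\infty$. Then a subsequence of $V_R(a_R+\cdot)$ converges in $C^1_{loc}$ to a solution $V$ on $\R^n$ with $V(0)=0$. This limit minimizes $I$ in every ball, as is seen by passing to the limit with a fixed perturbation $h$. If $V$ satisfies \eqref{growth}, then $V=AU$ by Lemma \ref{lem:rigid}, and the proposition follows. It remains to choose $a_R$ and to verify \eqref{growth}.

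\begin{claim}
This can be done when $n=2$.
\end{claim}
Identity \eqref{poho} on $B_R$ reads
\begin{equation}\label{poho2}
2\int_{B_R}(1-|V_R|)^2+R\int_{\partial B_R}|\partial_rV_R|^2=2\pi .
\end{equation}
The boundary values have degree one, so $V_R$ has a zero $a_R$.

Suppose that $R-|a_R|$ stays bounded along a sequence $R\to\infty$. Center the maps at the boundary point nearest to $a_R$ and pass to a limit. We get a solution $V$ in a half-plane, $C^1$ up to the boundary, which has a zero. On the boundary it equals a constant unit vector $e$, and its normal derivative vanishes by \eqref{poho2}. The function $\varphi=1-V\cdot e\ge0$ satisfies
\[
-\Delta\varphi+\varphi=1-\sigma\cdot e\ge0 .
\]
By Hopf's lemma and the strong maximum principle, $\varphi\equiv0$. This is impossible because $V$ has a zero.

Thus $R-|a_R|\to\infty$. By \eqref{poho2}, the entire limit $V$ satisfies $\int_{\R^2}(1-|V|)^2\le\pi$. This gives the first condition in \eqref{growth} along some sequence, and \eqref{poho} gives $P(r)\le1$ for all $r$. Claim 1 is proved.

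\begin{claim}
This can be done when $n\ge3$.
\end{claim}
We use the theorem of Lin \cite{Lin}: $u_*$ minimizes $\int_{B_1}|\nabla v|^2$ among $v\in H^1(B_1;\S^{n-1})$ with $v=x$ on $\partial B_1$. The minimum is $\Theta=\frac{n-1}{n-2}|\S^{n-1}|$. The minimizer is unique. Indeed, any minimizer, extended by $u_*$, minimizes in $B_2$. It is then analytic off a closed set of codimension three \cite{SU1}, and so it equals $u_*$.

Let $v_R(x)=V_R(Rx)$. Comparison with $u_*$ gives
\begin{equation}\label{upper}
\int_{B_1}|\nabla v_R|^2+R^2(1-|v_R|)^2=R^{2-n}I(V_R;B_R)\le\Theta .
\end{equation}
Every weak limit of $v_R$ takes values in $\S^{n-1}$ and has energy at most $\Theta$, so it is $u_*$. Hence $v_R\to u_*$ strongly in $H^1(B_1)$, and $R^2\int_{B_1}(1-|v_R|)^2\to0$.

Fix $\delta\in(0,\frac12)$. We show that $V_R$ has a zero in $B_{\delta R}$ when $R$ is large. Let $\eta>0$ be a small constant depending only on $n$. Choose $r_0<\delta/2$ such that, whenever $|y|=\delta$,
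\[
r_0^{2-n}\int_{B_{r_0}(y)}|\nabla u_*|^2<\frac\eta2,\qquad|u_*-u_*(y)|<\frac14\quad\text{on }B_{r_0}(y).
\]
Strong convergence and monotonicity give, for large $R$,
\[
r^{2-n}I(V_R;B_r(x))\le\eta\qquad\text{for }|x|=\delta R,\ \ 0<r\le r_0R .
\]

Let $m_r(x)$ be the mean of $V_R$ over $B_r(x)$. By Poincar\'e's inequality,
\[
\fint_{B_r(x)}|V_R-m_r(x)|\le C\sqrt\eta\le\tfrac14 .
\]
We also have $\fint_{B_r(x)}(1-|V_R|)\le\frac14$. For $r\ge1$ this follows from the bound on the potential term. For $r<1$ it follows from that bound on $B_2(x)$ and the uniform Lipschitz estimate. Therefore $|m_r(x)|\ge\frac12$.

As $r\to0$, $m_r\to V_R$ uniformly on $\partial B_{\delta R}$. At $r=r_0R$ we have $|m_r-u_*|<\frac12$ there, for large $R$. So the restriction of $V_R$ to $\partial B_{\delta R}$ is homotopic to $u_*$ in $\R^n\setminus\{0\}$, and $V_R$ has a zero inside.

Since $\delta$ was arbitrary, there are zeros with $|a_R|=o(R)$. For fixed $r$, monotonicity and \eqref{upper} give
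\[
r^{2-n}I(V_R;B_r(a_R))\le(R-|a_R|)^{2-n}\,\Theta R^{n-2}\to\Theta .
\]
So the limit satisfies $I(V;B_r)\le\Theta r^{n-2}$ for all $r$. Consequently
\[
\liminf_{r\to\infty}\ r^2\fint_{\partial B_r}|\nabla V|^2+(1-|V|)^2\le n-1,
\]
which implies \eqref{growth}. This proves Claim 2 and the proposition.
\end{proof}

\section{Minimality and stability of the radial projection}\label{sec:min}
We return to $2\le d\le n$.

\begin{lemma}\label{lem:D}
Let $u:\R^n\to\S^{d-1}$ agree with $u_*$ outside a ball, and put $w=u-u_*$. Then $\D_\e(w)\ge0$ for every $\e>0$.
\end{lemma}
\begin{proof}
By scaling we may take $\e=1$. Let $h\in C_c^\infty(\R^n;\R^d)$. Apply Proposition \ref{prop:vortex} in the variable $\hat x$ and integrate over the remaining variables. Since $-\Delta U+U=u_*$ and $|U|=u_*\cdot U$, the result is
\[
\int|\nabla h|^2+|h|^2\ge2\int\big(|U+h|-u_*\cdot(U+h)\big).
\]
We have $|U+h|\ge u\cdot(U+h)$, and so
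\begin{equation}\label{dual}
\int|\nabla h|^2+|h|^2\ge2\int w\cdot(U+h).
\end{equation}
As $w$ is bounded with compact support, \eqref{dual} extends by density to all $h\in H^1$. Take $h=G*w$. The left side becomes $\int w\cdot h$, and therefore
\[
0\le-2\int w\cdot U-\int w\cdot(G*w)=\D_1(w).\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:min}}]
Lemmas \ref{lem:expand} and \ref{lem:D} already show that $u_*$ is minimizing. The right side of \eqref{stab} comes from large $\e$. By scaling, assume $R=1$.

Let $\e\ge1$. Since $f(r)/r$ is nonincreasing, $f(|\hat x|/\e)\ge f(1)|\hat x|/\e$ on $B_1$. Next,
\[
2|w(x)||w(y)|\le|w(x)|^2\frac{|\hat x|}{|\hat y|}+|w(y)|^2\frac{|\hat y|}{|\hat x|},
\]
which gives
\[
\int w\cdot(G_\e*w)\le\Big(\sup_{x\in B_1}\int_{B_1}\frac{G_\e(x-y)}{|\hat y|}\,dy\Big)\int|\hat x||w|^2 .
\]
By the rearrangement inequality in the variable $\hat y$, the supremum is at most
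\[
\int_{B_2}\frac{G_\e(y)}{|\hat y|}\,dy=\frac1\e\int_{B_{2/\e}}\frac{G(y)}{|\hat y|}\,dy .
\]
The function $G(y)/|\hat y|$ is integrable because $d\ge2$, so this is $o(1/\e)$. Thus there is $\e_0=\e_0(n,d)$ such that
\[
\D_\e(w)\ge\frac{f(1)}{2\e}\int|\hat x||w|^2\qquad\text{for }\e\ge\e_0 .
\]
Insert this into \eqref{expand}, and use Lemma \ref{lem:D} for $\e<\e_0$. This proves \eqref{stab}.

Finally, suppose that $u=u_*$ outside a bounded open set $\Omega\subset B_R$. Then the energy difference in $\Omega$ equals that in $B_R$, which gives the last assertion.
\end{proof}

\begin{remark}
Lemma \ref{lem:D} does not involve $s$. So $u_*$ is minimizing for every kernel that is a positive superposition of the $G_\e$, provided its energy is locally finite.
\end{remark}

In high dimensions $u_*$ remains minimizing when the target is enlarged.

\begin{lemma}\label{lem:hardy}
Suppose that the constants \eqref{constants}, computed in dimension $d$, satisfy $\Lambda\le H_0$. Then $u_*:\R^n\to\S^k$ is minimizing for all $n\ge d$ and $k\ge d-1$.
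\end{lemma}
\begin{proof}
With $w$ as in Lemma \ref{lem:expand},
\[
\D_\e(w)=\frac12\iint G_\e(x-y)|w(x)-w(y)|^2-\int\big(1-f(|\hat x|/\e)\big)|w|^2 .
\]
By \eqref{subord} and \eqref{symbol}, we have $\int(1-f(|\hat x|/\e))\,d\nu(\e)=u_*\cdot(-\Delta)^su_*=\Lambda|\hat x|^{-2s}$. So the energy difference equals
\[
\|(-\Delta)^{s/2}w\|_{L^2}^2-\Lambda\int|\hat x|^{-2s}|w|^2 .
\]
Herbst's inequality \cite{Her} states that $(-\Delta)^s\ge H_0|\hat x|^{-2s}$ on $\R^d$. Since $|\xi|\ge|\hat\xi|$, it also holds on $\R^n$. Hence the difference is nonnegative.
\end{proof}

\section{Stable cones and regularity}\label{sec:cone}
Let $u$ be a nonconstant stable cone, restricted to $\S^{n-1}$, and let $k\ge2$. Put
\[
b=\int u,\qquad m=|b|<1,\qquad z=u-b,\qquad\mu=\int|z|^2=1-m^2,
\]
and $a=u\cdot z=\mu-b\cdot z$. For two points of the sphere, put
\[
\delta=1-u\cdot\tilde u=\tfrac12|z-\tilde z|^2,\qquad\zeta=\tfrac12\big(|z|^2+|\tilde z|^2\big).
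\]
Our test fields are
\[
v_i=a\,e_i-u^iz,\qquad i=1,\dots,k+1 .
\]
They satisfy $v_i\cdot u=0$.

\begin{lemma}\label{lem:trace}
We have
\begin{equation}\label{trace}
\begin{split}
\sum_i\Q(v_i)={}&-(k-2)\iint K\delta+(k-1)\langle Ta,a\rangle+\langle Tz,z\rangle\\
&-\iint K_*\delta^2-\iint\kappa\,\delta\,\zeta .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Write $v_i=p_i-r_i$, where
\[
p_i=e_i-u^iu,\qquad r_i=(b\cdot u)e_i-u^ib .
\]
The field $r_i$ is a constant matrix applied to $u$, so $(L-\rho)r_i=0$. As $L-\rho$ is symmetric, $\langle(L-\rho)v_i,v_i\rangle=\langle(L-\rho)p_i,p_i\rangle$. Now
\[
\sum_i|p_i|^2=k,\qquad\frac12\sum_i|p_i-\tilde p_i|^2=1-(u\cdot\tilde u)^2=2\delta-\delta^2,\qquad\int\rho=\iint K\delta .
\]
Therefore
\[
\sum_i\langle(L-\rho)v_i,v_i\rangle=-(k-2)\iint K\delta-\iint K\delta^2 .
\]
For the other part of $\Q$, use $z\cdot\tilde z=\zeta-\delta$ to get
\[
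\sum_iv_i\cdot\tilde v_i=(k-1)a\tilde a+(u\cdot\tilde u)(z\cdot\tilde z)=(k-1)a\tilde a+z\cdot\tilde z-\delta\zeta+\delta^2 .
\]
Integrate this against $\kappa$, add the two parts, and use $K-\kappa=K_*$.
\end{proof}

We bound the terms of \eqref{trace} with the help of the constants
\[
\theta=[\kappa],\qquad q=\int K_*(t)(1-t)^2\,d\tilde\omega,\qquad q'=\frac{\theta^2}{2H_0}.
\]
By \eqref{LT} and the Funk--Hecke formula, $\int K_*(1-C_\ell)\,d\tilde\omega=H_\ell-H_0$. Also $[K]=\Lambda$ and $1-C_2=\frac n{n-1}(1-t^2)$. Hence
\begin{equation}\label{thetaq}
\theta=\Lambda+H_0-H_1,\qquad q=2(H_1-H_0)-\frac{n-1}n(H_2-H_0).
\end{equation}
Since $\kappa$ is increasing, $\int\kappa(t)\,t\,d\tilde\omega\ge0$. So $0<\theta\le H_0$.

\begin{proposition}\label{prop:F}
If $u:\R^n\to\S^k$ is a nonconstant stable cone and $k\ge2$, then $(k-2)\Lambda\le kH_0$. If moreover $n\ge3$, then $F(m)\ge0$, where
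\[
F(m)=k(H_0-\Lambda)+\frac{n-1}n(H_2-H_0)+(2\theta-q')m-(k\theta-q-q')m^2 .
\]
\end{proposition}
\begin{proof}
Lemma \ref{lem:gap}, applied to $K$ and to $\kappa$, gives
\begin{equation}\label{b1}
\iint K\delta\ge\Lambda\mu,\qquad\iint\kappa\delta\ge\theta\mu .
\end{equation}
If $\phi$ has mean zero, the same lemma gives
\[
\langle T\phi,\phi\rangle=H_0\int|\phi|^2-\frac12\iint\kappa|\phi-\tilde\phi|^2\le(H_0-\theta)\int|\phi|^2 .
\]
We apply this to $z$ and to $b\cdot z$, noting that $\int(b\cdot z)^2\le m^2\mu$. This yields
\begin{equation}\label{b2}
\begin{split}
\langle Tz,z\rangle&\le(H_0-\theta)\mu,\\
\langle Ta,a\rangle&\le H_0\mu^2+(H_0-\theta)m^2\mu=(H_0-\theta m^2)\mu .
\end{split}
\end{equation}
The last two terms of \eqref{trace} are nonpositive. So Lemma \ref{lem:Q} gives
\[
0\le\sum_i\Q(v_i)\le\big(-(k-2)\Lambda+kH_0\big)\mu,
\]
which is the first assertion.

Now let $n\ge3$. We estimate the two terms that were dropped. Put $\varrho^2=2(1-t)$ and substitute $2\sinh(\tau/2)=\varrho y$ in the definition of $K_*$. This gives
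\[
(1-t)K_*(t)=C\varrho^{3-n-2s}\int_\R(1+y^2)^{-\frac n2-s}\Big(1+\frac{\varrho^2y^2}4\Big)^{-\frac12}dy,
\]
which is increasing in $t$. Apply Lemma \ref{lem:gap} to this kernel, and use the pointwise inequality $\delta^2\ge2\mu(1-t)\delta-\mu^2(1-t)^2$. We get
\begin{equation}\label{b3}
\iint K_*\delta^2\ge2q\mu^2-q\mu^2=q(1-m^2)\mu .
\end{equation}
Next, $|u+\tilde u|=\sqrt{4-2\delta}\le2-\delta/2$, and so
\[
\zeta=1+m^2-b\cdot(u+\tilde u)\ge(1-m)^2+\frac{m\delta}2 .
\]
By the Cauchy--Schwarz inequality and \eqref{b1}, $\iint\kappa\delta^2\ge\theta^2\mu^2/H_0$. Since $m\mu\ge m-m^2$, it follows that
\begin{equation}\label{b4}
\iint\kappa\delta\zeta\ge\big(\theta(1-m)^2+q'(m-m^2)\big)\mu .
\end{equation}
Inserting \eqref{b1}--\eqref{b4} into \eqref{trace} gives
\begin{align*}
0\le\frac1\mu\sum_i\Q(v_i)\le{}&-(k-2)\Lambda+(k-1)(H_0-\theta m^2)+H_0-\theta\\
&-q(1-m^2)-\theta(1-m)^2-q'(m-m^2).
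\end{align*}
By \eqref{thetaq}, the right side equals $F(m)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:cone}}]
Part (i) is the first assertion of Proposition \ref{prop:F}, and part (ii) is Lemma \ref{lem:hardy} with $d=n$.

For (iii), let $s=\frac12$. The values in the Appendix give, for $m\ge0$,
\begin{equation}\label{poly}
F(m)\le\begin{cases}
-0.63+0.59\,m-0.33\,m^2&\text{if }(n,k)=(3,3),\\
-0.16+0.95\,m-1.55\,m^2&\text{if }(n,k)=(4,4),\\
-0.07+1.28\,m-8.83\,m^2&\text{if }(n,k)=(5,13).
\end{cases}
\end{equation}
Each of these polynomials has negative discriminant, so $F<0$. In these dimensions $\Lambda>H_0$, so $F(m)$ decreases as $k$ grows. By Proposition \ref{prop:F}, there is no nonconstant stable cone.
\end{proof}

\begin{remark}
For $s=\frac12$ and $(n,k)=(3,2)$ one has exactly $F(0)=0$. If a stable cone $\R^3\to\S^2$ has $b=0$, then equality must hold in \eqref{b3}. This forces $\delta=1-t$, so $u=Ax/|x|$ with $A\in O(3)$. We do not know whether the assumption $b=0$ can be removed.
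\end{remark}

\begin{proof}[{\bf Proof of Theorem \ref{thm:reg}}]
We use two known facts for $s=\frac12$. The first is dimension reduction, see \cite{MS,MP}, which rest on the free boundary theory of \cite{DS,HL}. Let $N\ge2$, and suppose that every minimizing cone $\R^j\to\S^k$ with $2\le j<N$ is constant. Then the singular set of a minimizer in $\Omega\subset\R^n$ is empty if $n<N$, locally finite if $n=N$, and of dimension at most $n-N$ if $n>N$. The second fact is that minimizing cones $\R^2\to\S^k$ are constant for $k\ge2$ \cite{MP}.

Minimizing cones are stable. So the second fact and Theorem \ref{thm:cone}(iii) show that the hypothesis of dimension reduction holds with $N=N(k)$. This proves the first part.

For the converse we take $u_*$. If $k\le4$, it is minimizing with $d=k+1$ by Theorem \ref{thm:min}. If $k\ge5$, it is minimizing with $d=6$ by Lemma \ref{lem:hardy}, since in dimension six $\Lambda=15/8<2<H_0$. In both cases its singular set is $\{\hat x=0\}$.
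\end{proof}

\appendix
\section{The constants for half-harmonic maps}
Let $s=\frac12$ and $g(x)=\Gamma(\frac{x+1}2)/\Gamma(\frac x2)$. Then $g(x)g(x+1)=x/2$, and \eqref{constants} becomes
\[
\Lambda=2g(1)g(n),\qquad H_\ell=2g\Big(\ell+\frac{n-1}2\Big)^2 .
\]
We have $g(1)=\pi^{-1/2}$. Also
\[
h:=2g(3/2)^2=2\,\frac{\Gamma(5/4)^2}{\Gamma(3/4)^2}=1.094220,
\]
from $\Gamma(5/4)=0.9064025$ and $\Gamma(3/4)=1.2254167$ (all decimals are rounded). Together with \eqref{thetaq}, this gives the following table.
\[
\begin{array}{c|cccc|ccc}
n&\Lambda&H_0&H_1&H_2&\theta&q&q'\\\hline
3&4/\pi&2/\pi&\pi/2&8/\pi&0.33906&0.59511&0.09029\\
4&3/2&h&9/(4h)&25h/9&0.53796&0.46512&0.13224\\
5&16/(3\pi)&\pi/2&8/\pi&9\pi/8&0.72197&0.38057&0.16592
\end{array}
\]
The coefficients of $F$ are then
\[
\begin{array}{c|ccc}
(n,k)&F(0)&2\theta-q'&k\theta-q-q'\\\hline
(3,3)&-0.6366&0.5878&0.3318\\
(4,4)&-0.1642&0.9437&1.5545\\
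(5,13)&-0.0783&1.2780&8.8391
\end{array}
\]
and \eqref{poly} follows. For $n=2$ one has $\Lambda=1>H_0=1/(4h)$. For $n=6$ one has $\Lambda=15/8$ and $H_0=9/(4h)=2.0563$.

\end{document}
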